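\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,esint,hyperref}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{re}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\hg}{\widehat\gamma}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\sm}{\setminus}

\begin{document}

\title[Green functions on boundaries of mixed dimension]
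{Green functions, elliptic measure and rectifiability on boundaries of mixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a uniform domain in $\R^n$ whose boundary carries a doubling measure $\mu$, with no assumption on its dimension, and the degenerate elliptic operators attached to $\mu$. We prove that the square deviation of the Green function from affine functions, and the logarithm of the Poisson kernel, are bounded linearly by a square sum that measures the flatness of $\mu$ and the oscillation of the coefficients. This gives the Dahlberg--Kenig--Pipher theorem on boundaries of mixed dimension. For an explicit operator built from $\mu$ we prove the reverse inequality, using only the modulus of the gradient of the Green function. As a consequence, the Green function characterizes the rectifiability of doubling measures, both qualitatively and quantitatively.
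\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

In \cite{DLM2}, David, Li and Mayboroda proved that on $\R^n\sm\R^d$, $d<n-1$, the Green function of an operator with a weak Dahlberg--Kenig--Pipher (DKP) condition is almost affine: its distance to the multiples of $\dist(\cdot,\R^d)$ satisfies a Carleson estimate. They had treated the half-space in \cite{DLM1}. Their aim was a quantitative description of rectifiability in terms of the Green function. Here we give such a description, by two-sided linear inequalities, for boundaries that carry an arbitrary doubling measure. The dimension may change from one place or scale to another. The same estimate yields the absolute continuity of elliptic measure. We begin with some background.

When the boundary is Ahlfors regular, a great deal is known. In co-dimension one, uniform rectifiability and connectivity imply the $A_\infty$ property of harmonic measure \cite{Dah,DJ,Se} and of the elliptic measure of DKP operators \cite{KP}, and there is a converse \cite{HMMTZ}. In higher co-dimension the $A_\infty$ property was proved for suitable degenerate operators in \cite{DFM1,DM2,Fe}. Estimates for the Green function on uniformly rectifiable sets were obtained in \cite{DM1,DFM3,FLM}, and Feneuil and Li \cite{FL} characterized these sets by a Carleson condition on $\nabla|\nabla G|$. For the Laplacian, on boundaries that are lower content regular of co-dimension one, Azzam \cite{Az} compared the deviation of the Green function from affine functions, and a logarithmic integral of harmonic measure, with sums of $\beta$-numbers.

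Each of these results concerns a boundary of one given dimension. David, Feneuil and Mayboroda \cite{DFM2} constructed elliptic measures and Green functions in a much wider setting, where the boundary only carries a doubling measure, and left absolute continuity for later work. Analytic reformulations of the $A_\infty$ property in that setting were found in \cite{CY}. To our knowledge, no theorem of Dahlberg type and no free boundary result were available there. One obstacle is that uniform rectifiability is usually reached through weak conditions, which only count the scales where a set is far from flat. For doubling measures such conditions are too weak. A snowflake whose angles at the $k$-th step are $k^{-1/2}$ carries a doubling measure that is as flat as we like at all small scales, and it is not rectifiable (see \cite{ATT}). So the square sums themselves have to be estimated, in both directions.

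We now describe the setting. Let $\Omega\subset\R^n$, $n\ge2$, be an open set with unbounded boundary $\Gamma$, and write $\delta=\dist(\cdot,\Gamma)$. For $x\in\Gamma$, $r>0$ and $K\ge1$ put
\[
W_K(x,r)=\{X\in\Omega:\ |X-x|<Kr,\ \delta(X)>r/K\}.
\]
We assume that $\Omega$ is \emph{uniform}, which means two things. First, there is $c_1\in(0,\frac12]$ such that each $\Omega\cap B(x,r)$ contains a ball of radius $c_1r$; its center is called a corkscrew point. Second, for every $K$ there is $K'$ such that any two points of $W_K(x,r)$ are joined in $W_{K'}(x,r)$ by a curve of length at most $K'r$. Let $\mu$ be a doubling measure with support $\Gamma$. Thus, for some $C_0$ and $d_*>0$,
\begin{equation}\label{doubling}
\mu(B(x,\lambda r))\le C_0\lambda^{d_*}\mu(B(x,r))\qquad\text{for }x\in\Gamma,\ r>0,\ \lambda\ge1 .
\end{equation}
The operators are $L=-\divg A\nabla$, where $A$ is a real measurable matrix such that
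\begin{equation}\label{ellip}
|A|\le\Lambda w,\qquad A\xi\cdot\xi\ge\Lambda^{-1}w|\xi|^2,\qquad
w(X)=\frac{\mu(B(X,2\delta(X)))}{\delta(X)^{n-1}} .
\end{equation}
If $\mu$ is Ahlfors regular of dimension $d$, then $w\approx\delta^{d+1-n}$, as in \cite{DLM2}.

Some of these operators are determined by $\mu$ alone. Fix $s>d_*$, with $s>n$ if $d_*\ge n-1$, and set
\begin{equation}\label{def ws}
\begin{gathered}
L_s=-\divg w_s\nabla,\qquad w_s=(I_s\mu)^{s+2-n}(I_{s+1}\mu)^{n-1-s},\\
I_s\mu(X)=\int|X-y|^{-s}d\mu(y).
\end{gathered}
\end{equation}
By \eqref{doubling}, $w_s\approx w$. When $d_*<n-1$, the set $\R^n\sm\Gamma$ is automatically uniform (Remark \ref{re low}) and we may take $s=n-1$. The weight is then just the potential $|\cdot|^{1-n}*\mu$. Every doubling measure with unbounded support in a Euclidean space falls in this case once we enlarge the ambient space.

A \emph{flat measure} is $\nu=c\HH^d|_P$, where $c\ge0$ and $P$ is a plane of any dimension $0\le d\le n-1$. With such a measure we always associate
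\[
\rho=\dist(\cdot,P),\qquad m=n-1-d .
\]
For a ball $B$ of radius $r$, let $[\sigma]_B$ be the supremum of $|\int f\,d\sigma|$ over the $r^{-1}$-Lipschitz functions that vanish outside $B$. Finally put $\kappa=c_1/64$ and
\[
W(x,r)=\{X\in\Omega\cap B(x,r):\delta(X)>\kappa r\},\qquad
\|f\|_{x,r}=\Big(r^{-n}\int_{W(x,r)}|f|^2\Big)^{1/2}.
\]

\begin{defn}[Flatness of the measure and of the operator]
For $B=B(x,r)$, $x\in\Gamma$, set
\begin{align*}
\alpha(x,r)&=\inf_\nu\frac{[\mu-\nu]_B}{\mu(B)},\\
\gamma(x,r)&=\inf_{\nu,a,b}\Big\{\frac{[\mu-\nu]_B}{\mu(B)}+\frac{r^{n-1}}{\mu(B)}\big\|A\nabla\rho-a\,c\rho^{-m}(\nabla\rho+b)\big\|_{x,r}\Big\},
\end{align*}
where $\nu=c\HH^d|_P$ is flat, $a>0$ is a number, and $b$ is a vector parallel to $P$.
\end{defn}

The numbers $\alpha$ are those of Tolsa \cite{To1}, with the dimension left free as in \cite{ADT}. The second term in $\gamma$ is a weak DKP coefficient. When $\Gamma=\R^d$, the model matrices of \cite{DLM2} send $\nabla\rho$ to a vector of the form $a(\nabla\rho+b)$, and in a half-space every constant elliptic matrix does.

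By a \emph{solution in $B$} we shall always mean a positive weak solution of $Lu=0$ in $\Omega\cap B$ that has locally finite energy up to $\Gamma\cap B$ and whose trace vanishes there. A Green function with pole outside $B$ is an example. For such $u$ define
\begin{equation}\label{def beta}
\beta_u(x,r)=\inf_{\lambda,P}\frac{\|\nabla(u-\lambda\dist(\cdot,P))\|_{x,r}}{\|u/\delta\|_{x,r}},\qquad
\psi_u(x,r)=\inf_{\lambda}\frac{\||\nabla u|-\lambda\|_{x,r}}{\|u/\delta\|_{x,r}},
\end{equation}
where $\lambda\ge0$. Thus $\beta_u$ tells how far $u$ is from being affine, while $\psi_u\le\beta_u$ only sees the oscillation of $|\nabla u|$.

We integrate these numbers against $d\pi=d\mu(x)\,dr/r$. Given a ball $B=B(x_0,R)$ centered on $\Gamma$ and a nonempty Borel set $E\subset\Gamma\cap B$, the region above $E$ is
\[
S(E)=\{(x,r):\ x\in\Gamma,\ \dist(x,E)<r<R\}.
\]
Our first theorem assumes nothing beyond uniformity, \eqref{doubling} and \eqref{ellip}.

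\begin{thm}\label{mt1}
There are constants $M$ and $C$, depending only on $n$, $C_0$, $d_*$, $\Lambda$ and the uniformity constants, with the following property. Let $B$ and $E$ be as above and let $u$ be a solution in $MB$. Let $\omega$ be the elliptic measure of $-\divg A^T\nabla$ with a pole outside $2MB$, and put $k=\frac{\mu(B)}{\omega(B)}\frac{d\omega}{d\mu}$, where $d\omega/d\mu$ is the density of the absolutely continuous part. Then
\begin{equation}\label{eq mt1}
\iint_{S(E)}\beta_u^2\,d\pi+\int_E|\log k|\,d\mu\le C\mu(B)+C\iint_{S(E)}\gamma^2\,d\pi .
\end{equation}
\end{thm}

For the operators $L_s$ the estimate on $u$ can be reversed.

\begin{thm}\label{mt2}
Let $L=L_s$, and let $B$, $E$ and $u$ be as in Theorem \ref{mt1}. Then \eqref{eq mt1} holds with $\alpha$ in place of $\gamma$, and
\begin{equation}\label{eq mt2}
\iint_{S(E)}\alpha^2\,d\pi\le C\mu(B)+C\iint_{S(E)}\psi_u^2\,d\pi .
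\end{equation}
Here $C$ also depends on $s$.
\end{thm}

Let $\|f\|_{\cC}$ be the supremum of $\mu(B)^{-1}\iint_{B\times(0,R)}f^2d\pi$ over the balls $B=B(x_0,R)$ centered on $\Gamma$. We say that $\omega\in A_\infty(\mu)$ if for every $\eps>0$ there is $\eps'>0$ such that, for all $B$, all poles outside $2MB$ and all Borel sets $F\subset B$, the inequality $\omega(F)\le\eps'\omega(B)$ implies $\mu(F)\le\eps\mu(B)$.

\begin{cor}\label{cor Carl}
\begin{enumerate}
\item If $\|\gamma\|_{\cC}<\infty$, the elliptic measure of $-\divg A^T\nabla$ belongs to $A_\infty(\mu)$. For $L_s$ it is enough that $\|\alpha\|_{\cC}<\infty$.
\item Let $G$ be a Green function of $L_s$ with pole at infinity, that is, a solution in every ball. Then
\[
1+\|\alpha\|_{\cC}\approx1+\|\beta_G\|_{\cC}\approx1+\|\psi_G\|_{\cC}.
\]
\end{enumerate}
\end{cor}

For Ahlfors regular measures, $\|\alpha\|_{\cC}<\infty$ is uniform rectifiability \cite{To1}. So (1) contains the theorems of Dahlberg, David--Jerison, Semmes and Kenig--Pipher for unbounded boundaries, and (2) gives a linear bound for the Carleson constant of uniform rectifiability. For a simple example of mixed dimension, remove the positive vertical axis from the half-space $\R^3_+$, and let $\mu$ be the area on the plane plus $t\,dt$ on the axis. Then $\alpha(x,r)\le C\min(1,r/|x|)$, and $\|\alpha\|_\cC<\infty$.

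There is also a pointwise statement. Recall that a measure is $d$-rectifiable if it is absolutely continuous with respect to $\HH^d$ and carried by countably many $d$-dimensional Lipschitz graphs. The \emph{rectifiable part} of $\mu$ is the largest Borel set, up to $\mu$-null sets, on which $\mu$ is a sum of $d$-rectifiable measures with $0\le d\le n-1$.

\begin{cor}\label{cor ae}
Let $G$ and $\omega$ be the Green function and the elliptic measure of $L_s$, with any pole in $\Omega$. For $\mu$-almost every $x$ the following are equivalent:
\begin{enumerate}
\item $x$ lies in the rectifiable part of $\mu$;
\item $\int_0^{r_0}\beta_G(x,r)^2\frac{dr}r<\infty$ for small $r_0$;
\item $\int_0^{r_0}\psi_G(x,r)^2\frac{dr}r<\infty$ for small $r_0$.
\end{enumerate}
Moreover, $0<d\omega/d\mu<\infty$ at $\mu$-almost every point of the rectifiable part.
\end{cor}

Let us comment on the limits of these results. By Theorem \ref{mt2}, the right-hand side of \eqref{eq mt1} has the correct size for $L_s$. We prove the converse for these operators only. We do not claim a converse in terms of $\omega$; in higher co-dimension there are natural operators whose elliptic measure is comparable to $\mu$ on every Ahlfors regular set \cite{DEM}. Because of the term $C\mu(B)$, we also say nothing about small Carleson norms.

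The proofs use no parametrization of $\Gamma$ and no approximating subdomain. As in \cite{DFM3,FLM}, we compare $u$ with a smooth distance $D$ by studying $\log(u/D)$. The new point in Theorem \ref{mt1} is that the term of the resulting identity that is linear in $\nabla\log(u/D)$ can be computed. Up to errors controlled by $\gamma$, it is the relative entropy of $\mu$ with respect to $\omega$, and it comes with the good sign. Both halves of \eqref{eq mt1} follow at once. For Theorem \ref{mt2} we start from the fact, used in \cite{DEM,FL}, that a function whose gradient has constant modulus is the distance to a convex set. This would only give a weak condition. We therefore also prove a Liouville theorem for the linearized problem, and deduce a pointwise bound for $\alpha$ whose errors can be absorbed.

Section \ref{sec pre} recalls the elliptic theory and some facts about flat measures. In Section \ref{sec approx} we construct $D$ and compute its flux. Theorem \ref{mt1} is proved in Section \ref{sec direct}, Theorem \ref{mt2} in Section \ref{sec conv}, and the corollaries in Section \ref{sec cor}.

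\section{Preliminaries}\label{sec pre}

Constants depend on the parameters listed in Theorem \ref{mt1}, and on $s$ when $L_s$ is involved. Taking $c=0$ shows that $\alpha$ and $\gamma$ are bounded. If $B\subset B'$ have radii $r$ and $r'$, then $[\sigma]_B\le(r'/r)[\sigma]_{B'}$.

\subsection{Whitney regions and elliptic theory}
Let $\|f\|_{K;x,r}$ be defined like $\|f\|_{x,r}$, with $W_K(x,r)$ as the domain of integration. Chaining the Poincar\'e inequality along the curves given by uniformity, we find for each $K$ a constant $K''$ such that
\begin{equation}\label{Poinc}
\inf_{c\in\R}\|f-c\|_{K;x,r}\le C_K\,r\,\|\nabla f\|_{K'';x,r}.
\end{equation}
Put $d\mm=w\,\delta^{-1}dX$. For fixed $X\in\Omega$,
\begin{equation}\label{Fub}
\begin{gathered}
\pi\{(x,r):X\in W_K(x,r)\}\le C_K\,\mu(B(X,2\delta(X))),\\
X\in W(x,r)\quad\text{if }|x-X|<2\delta(X)<r<4\delta(X).
\end{gathered}
\end{equation}
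With Fubini's theorem, this lets us pass between $\iint\|f\|_{K;x,r}^2d\pi$ and $\int|f|^2d\mm$.

Fubini's theorem and the corkscrew condition give $\int_{\Omega\cap B(x,r)}w\approx r\mu(B(x,r))$, and $w$ is comparable to a constant on each ball $B(X,\delta(X)/2)$. Hence $\Omega$, $\mu$ and $w\,dX$ satisfy the hypotheses (H1)--(H6) of \cite{DFM2}. Besides the interior Harnack and Caccioppoli inequalities, we use the following results from there.

\begin{lem}[\cite{DFM2}]\label{lem DFM}
Let $B=B(x_0,R)$ have corkscrew point $X_B$, and let $K\ge1$. Let $u$ and $\omega$ be as in Theorem \ref{mt1}, with $M$ large enough in terms of $K$. Then $u/u(X_B)$, extended by zero outside $\Omega$, is bounded and H\"older continuous at scale $R$ in $B$, with uniform bounds. The measure $\omega$ is doubling on the balls $B(y,t)$ with $y\in\Gamma\cap2B$ and $t\le4R$. For these balls,
\begin{equation}\label{CFMS}
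\frac{u(X)}{t}\approx\frac{u(X_B)}{R}\,k(y,t)\ \text{ on }W_K(y,t),\quad\text{where }
k(y,t)=\frac{\mu(B)}{\omega(B)}\,\frac{\omega(B(y,t))}{\mu(B(y,t))}.
\end{equation}
\end{lem}

Estimate \eqref{CFMS} combines two theorems of \cite{DFM2}: the comparison principle, applied to $u$ and the Green function, and the comparison of the Green function with elliptic measure.

\begin{re}\label{re low}
By \eqref{doubling}, $\Gamma\cap B(x,r)$ is covered by $C\tau^{-d_*}$ balls of radius $\tau r$. Suppose that $d_*<n-1$. Then $\HH^{n-1}(\Gamma)=0$ and $\R^n\sm\Gamma$ has corkscrew points. Given $X_1,X_2\in W_K(x,r)$, the vectors $Z$ with $|Z|<r/2K$ for which $Z+[X_1,X_2]$ comes within $\tau r$ of $\Gamma$ fill a volume at most $C_K\tau^{n-1-d_*}r^n$. For small $\tau$ some translate stays away from $\Gamma$. Hence $\R^n\sm\Gamma$ is uniform.
\end{re}

\subsection{Flat measures}
The next two lemmas are variants of facts in \cite{To1,ATT}.

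\begin{lem}\label{lem close}
For $0<\tau\le\frac14$ there is $\eps(\tau)>0$ with the following property. Let $B=B(x,r)$, $x\in\Gamma$, and let $\nu=c\HH^d|_P$ satisfy $[\mu-\nu]_B\le\eps(\tau)\mu(B)$. Then $d\le d_*$ and $cr^d\approx\mu(B)$. Every point of $\Gamma\cap\frac12B$ lies within $\tau r$ of $P$, and every point of $P\cap\frac12B$ lies within $\tau r$ of $\Gamma$.
\end{lem}

\begin{proof}
Assume $r=\mu(B)=1$, and test with $f_{z,t}=(t-|\cdot-z|)_+$, $t\le\frac12$. For $z\in\Gamma\cap\frac12B$ we have $\int f_{z,t}\,d\mu\gtrsim t^{1+d_*}$, so $P$ meets $B(z,\tau)$. The choice $z=x$, $t=\frac12$ then gives $c\approx1$. A small $t$ gives $t^{1+d_*}\lesssim t^{1+d}+\eps(\tau)$, which excludes $d>d_*$. For $z\in P\cap\frac12B$ we have $\int f_{z,\tau}\,d\nu\gtrsim\tau^{1+d}$, so $\Gamma$ meets $B(z,\tau)$.
\end{proof}

Set $\eps_0=\eps(\frac14)$. If $\alpha(x,r)<\eps_0$, the infimum that defines it is attained, by the lemma and compactness, and we call a minimizer a \emph{model} for $B(x,r)$. Otherwise the model is the zero measure on the plane $\{x\}$. In both cases $[\mu-\nu]_B\le C\alpha(x,r)\mu(B)$, $d\le d_*$, and $P$ meets $\frac14B$.

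Let $\langle\sigma\rangle_B\le[\sigma]_B$ be defined like $[\sigma]_B$, using only the test functions of class $C^2$ with $|\nabla^2f|\le r^{-2}$.

\begin{lem}\label{lem flat}
Let $B$ have radius $r$, and let $\nu=c\HH^d|_P$ and $\nu'=c'\HH^{d'}|_{P'}$, where both planes meet $\frac12\overline B$. Then
\begin{equation}\label{eq flat}
[\nu-\nu']_{\lambda B}\le C\lambda^{\max(d,d')}\langle\nu-\nu'\rangle_B\qquad\text{for }\lambda\ge1.
\end{equation}
If $c>0$ and $\langle\nu-\nu'\rangle_B\le\eps cr^d$ with $\eps$ small, then $d=d'$, $|c-c'|\le C\eps c$, and $P'$ is the graph over $P$ of an affine map bounded by $C\eps r$ on $P\cap B$.
\end{lem}

\begin{proof}
Let $B$ be the unit ball, let $c+c'=1$, and put $\eps=\langle\nu-\nu'\rangle_B$. Inequality \eqref{eq flat} is trivial unless $\eps$ is small. The parameters range over a compact set, on which $\eps$ is continuous and vanishes only when $\nu=\nu'$. So for small $\eps$ we have $d=d'$, $c\approx c'\approx1$, and $P'$ is the graph of a small affine map $\ell:P\to P^\perp$. Write points as $(z,t)\in P\times P^\perp$, and let $\|\ell\|=\sup_{P\cap B}|\ell|$. Take $0\le\vp\in C_c^\infty(B)$ equal to $1$ on $\frac34B$. The function $\vp\,t\cdot\ell(z)/\|\ell\|$ vanishes on $P$, and its integral against $\nu'$ is at least $C^{-1}\|\ell\|$. Hence $\|\ell\|\le C\eps$. Testing with $\vp$ now gives $|c-c'|\le C\eps$. We get \eqref{eq flat} by parametrizing $P'$ over $P$.
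\end{proof}

The weight $w_s$ depends on $\mu$ at all scales, so we need a version of $\alpha$ with a tail:
\[
\alpha^*(x,r)=\sum_{j\ge0}2^{-j\eta}\alpha(x,2^jr),\qquad\eta=\tfrac12\min(1,s-d_*).
\]

\begin{lem}\label{lem tail}
Let $B=B(x,r)$, and let $\nu_0$ be flat with $[\mu-\nu_0]_B=\eps\mu(B)$, $\eps\le\eps_0$. For $i\ge1$ let $\nu_i$ be a model for $2^iB$, and let $d_j$ be the largest dimension of $\nu_0,\dots,\nu_j$. Then
\begin{equation}\label{eq tail}
[\mu-\nu_0]_{2^jB}\le C\sum_{i=0}^j2^{(j-i)d_j}[\mu-\nu_i]_{2^iB}\le C2^{j(d_*+\eta)}\big(\eps+\alpha^*(x,r)\big)\mu(B).
\end{equation}
For the operator $L_s$ we have $\gamma\le C\alpha^*$.
\end{lem}

\begin{proof}
The planes of $\nu_i$ and $\nu_{i+1}$ meet $2^{i-1}B$. Write $\mu-\nu_0=(\mu-\nu_j)+\sum_{i<j}(\nu_{i+1}-\nu_i)$ and apply \eqref{eq flat} in $2^iB$. This gives the first inequality, and the second follows from \eqref{doubling}.

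For the last claim we may assume that $\alpha^*(x,r)$ is small. Let $\nu_0$ be a model for $B$. By \eqref{eq tail} and Lemma \ref{lem close} in $8B$, both $\mu$ and $\nu_0$ vanish on $B(X,\kappa r/2)$ when $X\in W(x,r)$. A dyadic decomposition of the kernel gives
\[
|I_s\mu(X)-I_s\nu_0(X)|\le C\sum_{j\ge0}(2^jr)^{-s}[\mu-\nu_0]_{2^jB}\le C\alpha^*(x,r)\mu(B)r^{-s},
\]
and similarly for $s+1$. Since $I_s\nu_0$ is a constant times $c\rho^{d-s}$, we obtain $w_s=a\,c\rho^{-m}(1+O(\alpha^*))$ on $W(x,r)$, where $a$ depends only on $n$, $d$ and $s$.
\end{proof}

\subsection{Truncated regions}
Fix $B=B(x_0,R)$ and $E\subset\Gamma\cap B$. To keep all integrals finite we take $0<h_0<R$ and set
\[
h=\max(\dist(\cdot,E),h_0),\qquad S_K=\{(x,r):h(x)<Kr,\ r<KR\},\qquad S=S_1 .
\]
The function $h$ is $1$-Lipschitz on $\R^n$, and $S$ increases to $S(E)$ as $h_0\to0$. No constant will depend on $h_0$. For each $x$, the $r$ with $(x,r)\in S_K\sm S$ have logarithmic length at most $2\log K$, and there are none unless $x\in(K^2+1)B$. Thus
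\begin{equation}\label{layer}
\pi(S_K\sm S)\le C_K\,\mu(B).
\end{equation}
Similarly $\iint_S\alpha(x,2^jr)^2d\pi\le\iint_S\alpha^2d\pi+Cj\mu(B)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{star}
\iint_S(\alpha^*)^2d\pi\le C\mu(B)+C\iint_S\alpha^2d\pi .
\end{equation}

\section{An approximate Green function and its flux}\label{sec approx}

We want a function $D\approx\delta$ whose flux $A\nabla D$ is, up to harmless terms, a vector field $F$ that carries $\mu$ away from the boundary by dilations.

We first define $F$. Fix smooth functions $\chi,\zeta:[0,\infty)\to[0,1]$ such that $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, $\zeta=0$ on $[0,\kappa/4]$, and $\zeta=1$ on $[\kappa/2,\infty)$. Given a smooth $D$ with $\delta/2\le D\le2\delta$ on $\Omega$, put, for $y\in\Gamma$ and $t>0$,
\begin{equation}\label{def F}
\begin{gathered}
e_{y,t}(X)=\frac1{Z_{y,t}}\,\chi\Big(\frac{|X-y|}t\Big)\zeta\Big(\frac{D(X)}t\Big)\mathbf 1_\Omega(X),\\
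F(X)=\iint e_{y,t}(X)\,(X-y)\,d\pi(y,t),
\end{gathered}
\end{equation}
where $Z_{y,t}\approx t^n$ makes $e_{y,t}$ a probability density. The function $e_{y,t}$ is supported in $W_{K_1}(y,t)$, with $K_1=16/\kappa$. Hence $|F|\le Cw$.

For a flat measure $\nu$ and a component $U$ of $\R^n\sm P$, let $e^\nu_{y,t}$ and $F_\nu$ be given by the same formulas, with $(\rho,U,\nu)$ in place of $(D,\Omega,\mu)$. By symmetry and scaling,
\[
F_\nu=C_d\,c\rho^{-m}\nabla\rho\quad\text{in }U,\qquad C_d>0,
\]
so that $\divg F_\nu=0$. For $b$ parallel to $P$, consider the antisymmetric matrix $\Sigma_{\nu,b}=\rho\,(b\otimes F_\nu-F_\nu\otimes b)$. Since $\rho F_\nu$ is constant in the direction $b$, its divergence, taken along rows, is
\begin{equation}\label{div Sigma}
\divg\Sigma_{\nu,b}=(F_\nu\cdot\nabla\rho)\,b=|F_\nu|\,b .
\end{equation}

We now glue these objects. Choose Whitney balls $B_j=B(X_j,\delta_j/2)$, $\delta_j=\delta(X_j)$, such that the balls $\frac1{50}B_j$ are disjoint and the balls $\frac1{10}B_j$ cover $\Omega$. Let $\{\xi_j\}$ be a smooth partition of unity with $\supp\xi_j\subset\frac15B_j$ and $|\nabla\xi_j|\le C/\delta_j$. Call $i$ and $j$ neighbors if $\frac15B_i$ meets $\frac15B_j$; then $\frac15B_j\subset B_i$. The boxes
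\[
T_j=\{(x,r):\ |x-X_j|<2\delta_j,\ 16\delta_j<c_1r<32\delta_j\}
\]
have bounded overlap, and $B_j\subset W(x,r)$ for $(x,r)\in T_j$. Pick $(x_j,r_j)\in T_j$ such that $\gamma_j=\gamma(x_j,r_j)$ satisfies
\begin{equation}\label{gammaj}
\gamma_j^2\,\pi(T_j)\le\iint_{T_j}\gamma^2d\pi .
\end{equation}

Call $j$ good if $\gamma_j$ is below a small constant. In that case Lemma \ref{lem close} and \eqref{ellip} confine the nearly optimal $(\nu,a,b)$ in the definition of $\gamma_j$ to a compact set. By Fatou's lemma there is a minimizer $(\nu_j,a_j,b_j)$. We divide $a_j$ by the constant $C_d$, and get
\begin{equation}\label{good j}
\Big(\fint_{B_j}\big|A\nabla\rho_j-a_j(F_{\nu_j}+|F_{\nu_j}|b_j)\big|^2\Big)^{1/2}\le C\gamma_jw(X_j).
\end{equation}
Also $\delta/2\le\rho_j\le2\delta$ and $|F_{\nu_j}|\approx w$ on $B_j$, $a_j\approx1$, and $|b_j|\le C$. Put $D_j=\rho_j$ and $\Sigma_j=\Sigma_{\nu_j,b_j}$. If $j$ is not good, put $D_j=\delta_j$, $a_j=1$ and $\Sigma_j=0$. Define
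\[
D=\sum\xi_jD_j,\qquad a=\sum\xi_ja_j,\qquad\Sigma=\sum\xi_j\Sigma_j .
\]
These are smooth in $\Omega$, the matrix $\Sigma$ is antisymmetric, and
\[
\delta/2\le D\le2\delta,\qquad a\approx1,\qquad|\nabla D|+\delta|\nabla a|\le C,\qquad|\Sigma|+\delta|\nabla\Sigma|\le Cw\delta .
\]
Let $F$ be given by \eqref{def F}, and define the error $\cE$ by
\begin{equation}\label{flux}
A\nabla D=a\,(F+\divg\Sigma)+\cE .
\end{equation}
We also need to measure how far $D$ is from being homogeneous about $y$:
\[
Q(y,t)=t^{-1}\sup_{X\in W_{K_1}(y,t)}|(X-y)\cdot\nabla D(X)-D(X)| .
\]
Let $K_2>K_1''+1$ be a large constant, and let $\hg(x,r)$ be the sum of the $\gamma_j$ with $X_j\in W_{K_2}(x,r)$. This sum has a bounded number of terms.

\begin{lem}\label{lem model}
If $K_2$ is large enough, then for all $x\in\Gamma$ and $r>0$,
\begin{equation}\label{eq errors}
\|\cE/w\|_{x,r}+\|\delta\nabla a\|_{x,r}+\fint_{B(x,r)}Q(y,r)\,d\mu(y)\le C\hg(x,r),
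\end{equation}
and there is a flat measure $\nu$ such that
\begin{equation}\label{eq Dflat}
\frac{[\mu-\nu]_{B(x,r)}}{\mu(B(x,r))}+\|\nabla(D-\rho)\|_{x,r}\le C\hg(x,r).
\end{equation}
\end{lem}

\begin{proof}
The left-hand sides are bounded (take $\nu=0$ in the second). So we may assume that $\hg=\hg(x,r)$ is very small. Then all the indices below are good.

\emph{Step 1: neighbors.} Let $i$ and $j$ be neighbors. The measures $\nu_i$ and $\nu_j$ are both close to $\mu$ in $B(x_j,8\delta_j)$. By Lemmas \ref{lem close} and \ref{lem flat} they have the same dimension, and their densities and planes agree up to relative errors $C(\gamma_i+\gamma_j)$. Compare the two inequalities \eqref{good j} on $\frac15B_j$. The component along $\nabla\rho_j$ gives $|a_i-a_j|\le C(\gamma_i+\gamma_j)$, and then $|b_i-b_j|\le C(\gamma_i+\gamma_j)$ as well.

\emph{Step 2: a single model.} Let $K=K_1^3$. Choose $i$ such that $\frac15B_i$ contains a corkscrew point of $B(x,Kr)$, and let $\nu=\nu_i$. The ball $B(x_i,r_i)$ contains $B(x,10Kr)$, so
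\begin{equation}\label{big ball}
[\mu-\nu]_{B(x,10Kr)}\le C\hg\,\mu(B(x,r)).
\end{equation}
By Lemma \ref{lem close}, $|\delta-\rho|\le r/10K$ on $B(x,Kr)$. If $K_2$ is large, every $j$ such that $\frac15B_j$ meets $W_K(x,r)$ is joined to $i$ by a bounded chain of neighbors with centers in $W_{K_2}(x,r)$. By Step 1, $(\nu_j,a_j,b_j)$ agrees with $(\nu,a_i,b_i)$ up to errors $C\hg$. The balls of the chain do not meet $P$, so $W_K(x,r)$ lies in one component $U$ of $\R^n\sm P$. Since $\sum\xi_j=1$ and $\sum\nabla\xi_j=0$, we get from \eqref{div Sigma} that on $W_K(x,r)$
\begin{equation}\label{on WK}
\frac{|D-\rho|}r+|\nabla(D-\rho)|+|a-a_i|+r|\nabla a|+\frac{\big|\divg\Sigma-|F_\nu|b_i\big|}w\le C\hg .
\end{equation}
This proves \eqref{eq Dflat} and the bound for $\nabla a$. Next, $|(X-y)\cdot\nabla\rho(X)-\rho(X)|\le\rho(y)$, so $Q(y,r)\le C\hg+\rho(y)/r$ for $y\in\Gamma\cap B(x,r)$. Testing \eqref{big ball} with $\rho/r$ times a cut-off gives the bound for $Q$. By \eqref{good j} and \eqref{on WK}, the bound for $\cE$ will follow once we show that $|F-F_\nu|\le C\hg\,w$ on $W(x,r)$.

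\emph{Step 3: the field $F$.} The set $\{X\in U\cap B(x,Kr):\rho(X)>2r/K\}$ is connected, avoids $\Gamma$ and meets $\Omega$. Hence it is contained in $W_K(x,r)$. Fix $X\in W(x,r)$. Only the pairs $(y,t)$ with $|y-X|\le2t$ and $\kappa r/4\le t\le K_1r$ contribute to $F(X)$ or $F_\nu(X)$. For such a pair with $y\in\Gamma$, both $e_{y,t}$ and $e^\nu_{y,t}$ are supported in $W_K(x,r)$. By \eqref{on WK} they differ by at most $C\hg r^{-n}$. Moreover, $y\mapsto e^\nu_{y,t}(X)(X-y)$ is $Cr^{-n}$-Lipschitz on the $r/K$-neighborhood of $P$, and the relevant part of $\Gamma$ lies within $r/10K$ of $P$. After multiplying by a cut-off, we can use \eqref{big ball} to replace $\mu$ by $\nu$. The total error is at most $C\hg\,r^{1-n}\mu(B(x,r))\approx\hg\,w(X)$.
\end{proof}

\section{Estimates for the Green function and the Poisson kernel}\label{sec direct}

In this section we prove Theorem \ref{mt1}. We take $M$ so large that all the regions below lie well inside $MB$. Put
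\[
\cG=\mu(B)+\iint_S\gamma^2d\pi .
\]
If $X_j\in W_{K_2}(x,r)$ and $(x,r)\in S_K$, then $T_j\subset S_{CK}$. So \eqref{Fub}, \eqref{gammaj} and \eqref{layer} give
\begin{equation}\label{sum hg}
\iint_{S_K}\hg^2d\pi\le C_K\,\cG .
\end{equation}

\subsection{The cut-off}
With $K_3=2K_2^2$, let
\[
\phi=\chi\Big(\frac h{K_3\delta}\Big)\,\chi\Big(\frac\delta{K_3R}\Big)\qquad\text{on }\Omega .
\]
This function is Lipschitz and compactly supported in $\Omega$, and $|\nabla\phi|\le C/\delta$. It equals $1$ on $W_{K_2}(x,r)$ for every $(x,r)\in S$. Conversely, if $W_{K_1}(x,r)$ meets $\supp\phi$, then $(x,r)\in S_C$. By \eqref{Fub}, \eqref{eq errors} and \eqref{sum hg},
\begin{equation}\label{int errors}
\int\phi\,\big(|\cE/w|^2+\delta^2|\nabla a|^2\big)\,d\mm\le C\cG .
\end{equation}

The function to be estimated is
\[
f=v+\log a,\qquad v=\log(u/D).
\]
By the Caccioppoli and Harnack inequalities, the averages of $\delta^2|\nabla v|^2$ and $\delta^2|\nabla f|^2$ on Whitney balls are bounded. Set
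\[
\cN=\int\phi\,\delta^2|\nabla f|^2d\mm<\infty,\qquad\Phi(x,r)=r\|\nabla f\|_{K_2;x,r}\le C .
\]
By \eqref{Fub} and \eqref{layer},
\begin{equation}\label{sum Phi}
\iint_{S_2}\Phi^2d\pi\le C\mu(B)+C\cN .
\end{equation}

Let $Y$ be the set of points of $\supp\phi$ that lie in $W_{K_1}(x,r)$ for some $(x,r)\notin S$. Then $\nabla\phi=0$ almost everywhere outside $Y$. We claim that
\begin{equation}\label{edge}
\int_Y\big(1+\delta|\nabla v|+\delta|\nabla f|\big)\,d\mm\le C\mu(B).
\end{equation}
Indeed, let $X\in Y$, with $(x,r)$ as above. Consider the pairs $(y,t)$ with $|y-x|<r/2$, and with $r/4<t<r/2$ if $h(x)\ge r$, or $r<t<2r$ otherwise (in which case $r\ge R$). They lie in $S_C\sm S$, they satisfy $X\in W_C(y,t)$, and their $\pi$-measure is comparable to $\mu(B(X,2\delta(X)))$. By Fubini's theorem, the integral in \eqref{edge} is at most $C\pi(S_C\sm S)$, and \eqref{layer} applies.

\subsection{The linear term is an entropy}

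\begin{lem}[Key lemma]\label{lem key}
We have
\[
\int\phi\,F\cdot\nabla f\,dX\ge\int_{\{h<R\}}|\log k(y,h(y))|\,d\mu(y)-C\cG-C(\cG\cN)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\bar f(y,t)=\int e_{y,t}f\,dX$. The function $\wt e=Z_{y,t}e_{y,t}$ satisfies
\[
t\partial_t\wt e+(X-y)\cdot\nabla\wt e=q,\qquad
q=\chi\Big(\frac{|X-y|}t\Big)\zeta'\Big(\frac Dt\Big)\frac{(X-y)\cdot\nabla D-D}t .
\]
An integration by parts gives $t\partial_t\int\wt ef=\int qf+\int\wt e\,(nf+(X-y)\cdot\nabla f)$. We use this for $f$ and for the constant $1$, and obtain
\begin{equation}\label{dilation}
t\partial_t\bar f(y,t)=\int e_{y,t}\,(X-y)\cdot\nabla f\,dX+\frac1{Z_{y,t}}\int q\,\big(f-\bar f(y,t)\big)\,dX .
\end{equation}
Now integrate \eqref{dilation} over $S$ against $\pi$.

The first term on the right becomes $\int F_S\cdot\nabla f$, where $F_S$ is defined like $F$ but with the integral restricted to $S$. The field $F_S$ vanishes outside $\supp\phi$, and on $\supp\phi\sm Y$ we have $\phi=1$ and $F_S=F$. So $|F_S-\phi F|\le Cw\mathbf 1_Y$. By \eqref{edge}, this term is $\int\phi F\cdot\nabla f+O(\mu(B))$.

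We have $|q|\le CQ(y,t)$. By \eqref{Poinc}, the second term is at most $CQ(y,t)\Phi(x,t)$ in absolute value, for every $x\in\Gamma\cap B(y,t)$. We average in $x$ and use Fubini's theorem, then \eqref{eq errors}, \eqref{sum hg} and \eqref{sum Phi}. The integral of this term is bounded by
\[
C\iint_{S_2}\Phi(x,r)\fint_{B(x,r)}Q(y,r)\,d\mu(y)\,d\pi(x,r)\le C\cG+C(\cG\cN)^{1/2}.
\]

The left-hand side integrates to $\int_{\{h<R\}}\big(\bar f(y,R)-\bar f(y,h(y))\big)d\mu(y)$, and $\{h<R\}\subset2B$. By \eqref{CFMS}, $\bar f(y,t)=\log(u(X_B)/R)+\log k(y,t)+O(1)$, and $k(y,R)\approx1$ by doubling. So this integral equals
\[
-\int_{\{h<R\}}\log k(y,h(y))\,d\mu(y)+O(\mu(B)).
\]
Finally, the weak type inequality for the maximal function of $\omega|_{3B}$ with respect to $\mu$ gives $\mu\{y\in2B:\sup_{t\le R}k(y,t)>\lambda\}\le C\mu(B)/\lambda$. Hence the integral of $\log^+k(y,h(y))$ is at most $C\mu(B)$, and the lemma follows.
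\end{proof}

\subsection{Proof of Theorem \ref{mt1}}
Test the equation with $\phi D/(au)=\phi e^{-f}$. Since $\nabla u=e^v(\nabla D+D\nabla v)$, this gives
\[
\int\frac\phi a\,A(\nabla D+D\nabla v)\cdot\nabla f=\int\frac1a\,A(\nabla D+D\nabla v)\cdot\nabla\phi .
\]
The right-hand side is $O(\mu(B))$ by \eqref{edge}. On the left we insert \eqref{flux} and $\nabla v=\nabla f-\nabla a/a$, and find
\begin{multline*}
\int\frac{\phi D}a\,A\nabla f\cdot\nabla f+\int\phi\,F\cdot\nabla f\\
=O(\mu(B))-\int\phi\,\divg\Sigma\cdot\nabla f+\int\phi\Big(\frac{D\,A\nabla a}{a^2}-\frac\cE a\Big)\cdot\nabla f .
\end{multline*}
The first integral is at least $C^{-1}\cN$. Since $\Sigma$ is antisymmetric,
\[
-\int\phi\,\divg\Sigma\cdot\nabla f=\int\sum_{i,l}\Sigma_{il}\,\partial_l\phi\,\partial_if ,
\]
first for smooth $f$ and then by approximation. This is $O(\mu(B))$ by \eqref{edge}. The last integral is at most $C(\cG\cN)^{1/2}$ by \eqref{int errors}. We apply Lemma \ref{lem key} and absorb $\cN$, which is finite. The result is
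\begin{equation}\label{main est}
\cN+\int_{\{h<R\}}|\log k(y,h(y))|\,d\mu(y)\le C\cG .
\end{equation}

We deduce slightly more than the bound on $\beta_u$, because later we shall need the same plane to serve for $u$ and for $\mu$. Set
\[
\wt\beta_u(x,r)=\inf_{\nu,\lambda}\Big\{\frac{[\mu-\nu]_{B(x,r)}}{\mu(B(x,r))}+\frac{\|\nabla(u-\lambda\rho)\|_{x,r}}{\|u/\delta\|_{x,r}}\Big\}\ge\beta_u(x,r).
\]
Let $\bar v$ be the mean of $v$ on $W(x,r)$. By Harnack's inequality, $e^v\approx e^{\bar v}\approx u/\delta$ there. With $\nu$ as in \eqref{eq Dflat},
\[
|\nabla u-e^{\bar v}\nabla\rho|\le Ce^{\bar v}\big(|v-\bar v|+|\nabla(D-\rho)|+r|\nabla v|\big).
\]
By \eqref{Poinc}, $\wt\beta_u(x,r)\le C\hg(x,r)+Cr\|\nabla v\|_{K_2;x,r}$. Then \eqref{Fub}, \eqref{sum hg}, \eqref{int errors} and \eqref{main est} give
\begin{equation}\label{eq tilde}
\iint_S\wt\beta_u^{\,2}\,d\pi\le C\mu(B)+C\iint_S\gamma^2d\pi .
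\end{equation}
Now let $h_0\to0$. On $E$ we have $h=h_0$, and $k(y,h_0)\to k(y)$ for $\mu$-almost every $y$. Estimate \eqref{eq mt1} follows from \eqref{main est}, \eqref{eq tilde} and Fatou's lemma. \qed

\section{From the Green function to the boundary}\label{sec conv}

From now on $L=L_s$. The first assertion of Theorem \ref{mt2} follows from Theorem \ref{mt1}, Lemma \ref{lem tail} and \eqref{star}. It remains to prove \eqref{eq mt2}.

\subsection{Two rigidity results}
In the first lemma $\Gamma$ may be bounded.

\begin{lem}\label{lem rigid}
Let $\Omega$ be a connected open set whose boundary $\Gamma\ne\emptyset$ is the support of a measure $\mu$ that satisfies \eqref{doubling}. Let $u\in C(\R^n)$ be positive with $L_su=0$ in $\Omega$, and zero elsewhere. If $|\nabla u|$ is constant on a ball contained in $\Omega$, then $\mu$ is flat, $\Omega$ is a component of the complement of its plane, and $u=\lambda\rho$ in $\Omega$.
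\end{lem}

\begin{proof}
The weight $w_s$ is real analytic in $\Omega$, hence so is $u$. Thus $|\nabla u|$ is constant in $\Omega$. The constant is not zero, and we may take it to be $1$. Then $u\le\delta$. The flow of $-\nabla u$ from $X$ has unit speed and must reach $\Gamma$ by time $u(X)$, so $u=\delta$ in $\Omega$. In particular $\delta$ is smooth there, and each point of $\Omega$ has a unique nearest point in $\R^n\sm\Omega$. By Motzkin's theorem, $\R^n\sm\Omega$ is convex.

We claim that $\delta=\dist(\cdot,P)$ on some open subset of $\Omega$, for some plane $P$. If $\R^n\sm\Omega$ has empty interior, take its affine hull and look above a relative interior point.

Otherwise $\Gamma$ is a convex hypersurface. Then $d_*\ge n-1$ by Remark \ref{re low}, so $s>n$. The nearest point projection maps the smooth hypersurface $\{u=1\}$ smoothly onto $\Gamma$. By the area formula it has rank $n-1$ somewhere, so $\Gamma$ is smooth on a relatively open patch. Let $\mathbf n$ be the normal pointing into $\Omega$ and let $\varkappa_i\ge0$ be the principal curvatures. The equation $\divg(w_s\nabla\delta)=0$ says that on the patch
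\begin{equation}\label{transport}
w_s(x+t\mathbf n)\prod_i(1+t\varkappa_i)=g(x)\qquad\text{for }t>0,
\end{equation}
with $g$ smooth and positive. Since $w_s\approx w$, the measure $\mu$ has a locally bounded density $\vartheta$ there. Letting $t\to0$ at Lebesgue points shows that $\vartheta$ is a constant times $g$, hence smooth. In principal coordinates $z$ on the tangent plane at $x$, the points $y\in\Gamma$ satisfy
\[
|x+t\mathbf n-y|^2=t^2+\sum(1+t\varkappa_i)z_i^2+O(t|z|^3+|z|^4).
\]
The linear part of $\vartheta$ is odd and $s>n$. Therefore
\[
I_s\mu(x+t\mathbf n)=C_s\,\vartheta(x)\,t^{n-1-s}\Big(1-\frac t2\sum\varkappa_i+o(t)\Big),
\]
and likewise for $s+1$. The exponents in \eqref{def ws} add up to $1$, so $w_s(x+t\mathbf n)=g(x)(1-\frac t2\sum\varkappa_i+o(t))$. On the other hand, \eqref{transport} gives $g(x)(1-t\sum\varkappa_i+o(t))$. Hence all the $\varkappa_i$ vanish on the patch, and the claim follows.

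By analyticity $\delta^2=\rho^2$ in $\Omega$. So $\Omega$ is a component of $\R^n\sm P$, and $\Gamma=P$. The equation now says that $\rho^mw_s$ is a function $g$ of the projection on $P$ alone. As above, $\mu$ has a density proportional to $g$. Since $|\nabla\log w_s|\le C/\rho$ and $\rho$ can be arbitrarily large, $g$ is constant.
\end{proof}

The second lemma is the linearization of the first. Let $P=\R^d$ with $d\le\min(d_*,n-1)$, and let $\nu=c\HH^d|_P$ with $c>0$. Write points as $(z,t)\in\R^d\times\R^{n-d}$, and $t=\rho\theta$ with $|\theta|=1$. For a distribution $\sigma$, we define $[\sigma]_B$ with smooth test functions. Suppose that
\begin{equation}\label{growth}
\supp\sigma\subset P,\qquad[\sigma]_{B(0,\lambda)}\le C\lambda^{d+\eta}\quad\text{for }\lambda\ge1 .
\end{equation}
Since $d+\eta<s$, a dyadic decomposition of the kernel defines $I_s\sigma$, which is real analytic off $P$. The variation of $\log w_s$ at $\nu$ in the direction $\sigma$ is
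\begin{equation}\label{def Theta}
\Theta=(1+p)\frac{I_s\sigma}{I_s\nu}-p\,\frac{I_{s+1}\sigma}{I_{s+1}\nu},\qquad p=s+1-n .
\end{equation}

\begin{lem}\label{lem Liouv}
Assume \eqref{growth}, and that $\partial_\rho^3(\rho\Theta)=0$ on a nonempty open subset of $\R^n\sm P$. Then
\begin{equation}\label{tangent}
\sigma(f)=\int_P\big(\sigma_0f+\sigma_1\cdot\nabla_tf\big)\,dz,
\end{equation}
where $\sigma_0$ is a constant and $\sigma_1:P\to P^\perp$ is affine.
\end{lem}

\begin{proof}
By analyticity, on a component of $\R^n\sm P$ we have
\[
c\,\Theta=\rho^{-1}\Theta_{-1}(z,\theta)+\Theta_0(z,\theta)+\rho\,\Theta_1(z,\theta).
\]
From \eqref{growth} we get $|\nabla_z^j\Theta|\le C\rho^{\eta-j}$ for $\rho\ge1+|z|$ and $j=0,1,2$. Let $\rho\to\infty$ and recall that $\eta<1$. We find in turn that $\Theta_1=0$, that $\nabla_z\Theta_0=0$, and that $\nabla_z^2\Theta_{-1}=0$.

The distribution $\sigma$ has order at most one and is supported in $P$. So it has the form \eqref{tangent} for some distributions $\sigma_0$ and $\sigma_1$ on $P$; see \cite[Theorem 2.3.5]{Ho}. Let $\vp^s$ be the probability density on $\R^d$ proportional to $(1+|z|^2)^{-s/2}$, and use a subscript $\rho$ for $L^1$-normalized dilations. A direct computation gives
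\[
c\,\frac{I_s\sigma}{I_s\nu}=\sigma_0*\vp^s_\rho+\frac{s-d}\rho\,\theta\cdot\sigma_1*\vp^{s+2}_\rho,
\qquad\int z_i^2\vp^{s+2}dz=\frac1{s-d}.
\]
Thus $c\,\Theta=\sigma_0*\vp_\rho+\rho^{-1}\theta\cdot\sigma_1*\wt\vp_\rho$, with radial kernels that satisfy
\[
\int\vp=1,\qquad\int\wt\vp=s-d-p=m,\qquad\int z_i^2\wt\vp=1 .
\]
As $\rho\to0$ we have, in the sense of distributions,
\begin{equation}\label{expand}
\sigma_0*\vp_\rho\to\sigma_0,\qquad\sigma_1*\wt\vp_\rho=m\sigma_1+\tfrac12\rho^2\Delta\sigma_1+o(\rho^2).
\end{equation}
Indeed, this is Taylor's formula for compactly supported distributions. By \eqref{growth}, the parts of $\sigma_0$ and $\sigma_1$ far from a given compact set contribute $O(\rho^{s-d})$ and $O(\rho^{s+2-d})$ there.

Comparing the two expressions for $\Theta$, we get $m\,\theta\cdot\sigma_1=\Theta_{-1}$ and $\sigma_0=\Theta_0$. So $\sigma_0$ is constant, and $\sigma_1$ is affine if $m\ge1$. If $m=0$, then $c\,\Theta=\sigma_0=\sigma_0*\vp_\rho$, so $\sigma_1*\wt\vp_\rho=0$. By \eqref{expand}, $\sigma_1$ is harmonic. Test \eqref{growth} with $t$ times a radial bump and use the mean value property. This gives $|\sigma_1(z)|\le C(1+|z|)^{1+\eta}$, so $\sigma_1$ is affine in this case too.
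\end{proof}

\subsection{A pointwise estimate}

\begin{prop}\label{prop point}
There is $C_1$ such that for every $0<\eps\le\frac14$ there is $N=N(\eps)$ with the following property. If $x\in\Gamma$ and $u$ is a solution in $B(x,Nr)$, then
\begin{equation}\label{eq point}
\alpha(x,r)\le N\psi_u(x,r)+\eps\wt\beta_u(x,r)+\eps\alpha^*(x,r)+C_1\eps\fint_{B(x,2r)}\alpha(y,\eps r)\,d\mu(y).
\end{equation}
The constant $C_1$ does not depend on $\eps$.
\end{prop}

\begin{proof}
The constant $C_1$ is chosen in Step 3. Fix $\eps$, and suppose that \eqref{eq point} fails with $N=k$ for some $\Omega_k$, $\mu_k$, $u_k$, $k\to\infty$, all with the same structural constants. We may assume that $x=0$, $r=1$, $\mu_k(B(0,1))=1$, and that $u_k=1$ at a corkscrew point of $B(0,1)$. Let $\alpha_k\in(0,1]$ be the left-hand side of \eqref{eq point}. Then, at $(0,1)$,
\begin{equation}\label{contra}
\psi_{u_k}\le\alpha_k/k,\qquad\wt\beta_{u_k}+\alpha^*\le\alpha_k/\eps .
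\end{equation}
We pass to subsequences freely. In Steps 1 and 2 the constants may depend on $\eps$.

\emph{Step 1: the limit is flat.} By \eqref{doubling}, $\mu_k$ converges weakly to a measure $\mu$ that satisfies \eqref{doubling}, perhaps with a larger $C_0$, and $\Gamma_k\to\Gamma=\supp\mu$ locally in the Hausdorff distance. The $1$-Lipschitz functions $\dist(\cdot,\R^n\sm\Omega_k)$ converge; let $\Omega$ be the set where the limit is positive. By uniformity, $\Omega$ is connected and $\partial\Omega=\Gamma$. The weights converge smoothly on compact subsets of $\Omega$. By Lemma \ref{lem DFM} and Harnack's inequality, $u_k\to u$ locally uniformly in $\R^n$ and smoothly in $\Omega$, where $u$ is as in Lemma \ref{lem rigid}.

There is a fixed ball $B'$ contained in all the regions $W(0,1)$, and $|\nabla u|$ is constant on it by \eqref{contra}. By Lemma \ref{lem rigid}, $\mu=c\HH^d|_P$, and after a normalization $u=\rho$ in $\Omega$. In particular $\alpha_k\to0$. We take $P=\R^d$.

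\emph{Step 2: linearization.} By \eqref{contra} there are flat measures $\nu_k=c_k\HH^d|_{P_k}\to\mu$ and numbers $\lambda_k\to1$ such that
\[
[\mu_k-\nu_k]_{B(0,1)}+\|\nabla(u_k-\lambda_k\rho_k)\|_{L^2(B')}\le C\alpha_k .
\]
We divide $u_k$ by $\lambda_k$. Put $\sigma^k=(\mu_k-\nu_k)/\alpha_k$. By \eqref{eq tail} and \eqref{contra},
\begin{equation}\label{unif sigma}
[\sigma^k]_{B(0,2^j)}\le C2^{j(d_*+\eta)}.
\end{equation}
So $\sigma^k$ converges to a distribution $\sigma$, which is supported in $P$. For fixed $j$ and large $k$, the models for $B(0,2^i)$, $i\le j$, are close to $\mu$ and have dimension $d$, and $\mu_k(B(0,2^i))\le C2^{id}$. The first inequality in \eqref{eq tail}, with \eqref{contra}, then shows that $\sigma$ satisfies \eqref{growth}.

Let $w_s^{\mu_k}$ and $w_s^{\nu_k}$ be the weights \eqref{def ws} of the two measures. By \eqref{unif sigma}, $I_s\sigma^k\to I_s\sigma$ uniformly on $B'$, and likewise for $s+1$. Hence on $B'$
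\[
w_s^{\mu_k}=w_s^{\nu_k}(1+\alpha_k\Theta^k),\qquad\nabla u_k=\nabla\rho_k+\alpha_k\nabla g_k,
\]
where $\Theta^k$ converges uniformly to the function $\Theta$ of \eqref{def Theta}, and $g_k$ converges weakly in $H^1(B')$ to some $g$. Since
\[
0\le\frac{|\nabla u_k|-1}{\alpha_k}-\nabla\rho_k\cdot\nabla g_k\le\frac{\alpha_k}2|\nabla g_k|^2,
\]
the first inequality in \eqref{contra} shows that $\partial_\rho g$ is constant. On a smaller open set, then, $g$ is a multiple of $\rho$ plus a function $g_0(z,\theta)$.

Next subtract $\divg(w_s^{\nu_k}\nabla\rho_k)=0$ from the equation for $u_k$, divide by $\alpha_k$, and pass to the limit. We obtain $\divg\big(\rho^{-m}(\nabla g+\Theta\nabla\rho)\big)=0$. So $g$ is smooth, and in polar coordinates
\[
\partial_\rho\Theta=-\Delta_zg_0-\rho^{-2}\Delta_\theta g_0 ,
\]
where the last term is absent if $m=0$. Thus $\partial_\rho^3(\rho\Theta)=0$ on an open set, and Lemma \ref{lem Liouv} applies.

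Let $O_k$ be isometries that tend to the identity and map $P$ to $P_k$. Let $\nu_k'$ be the image of $(c_k+\alpha_k\sigma_0)\,dz$ under $z\mapsto O_k(z,\alpha_k\sigma_1(z)/c_k)$. It is a flat measure, because $\sigma_0$ is constant and $\sigma_1$ is affine. By Taylor's formula, $(\nu_k'-\nu_k)/\alpha_k\to\sigma$ uniformly on bounded sets of $C^2$ functions that vanish outside $B(0,2)$. The same holds for $\sigma^k$, by \eqref{unif sigma} and the Arzel\`a--Ascoli theorem. Therefore
\begin{equation}\label{smooth small}
\langle\mu_k-\nu_k'\rangle_{B(0,2)}=o(\alpha_k).
\end{equation}

\emph{Step 3: Lipschitz test functions.} From here on $C$ does not depend on $\eps$. Let $f$ be $1$-Lipschitz and vanish outside $B(0,1)$. By mollification, $f=f_1+f_2$, where both functions are supported in $\overline B(0,\frac54)$, $\|f_1\|_{C^2}\le C/\eps$, $|f_2|\le\eps$, and $f_2$ is $2$-Lipschitz. By \eqref{smooth small}, $\int f_1\,d(\mu_k-\nu_k')=o(\alpha_k)$, uniformly in $f$.

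Let $\{z_i\}$ be a maximal $\eps/16$-separated subset of $\Gamma_k\cap B(0,\frac32)$. Take $C/\eps$-Lipschitz functions $0\le\vartheta_i\le1$, supported in $B(z_i,\eps/2)$, whose sum is $1$ on $\bigcup B(z_i,\eps/4)$. For large $k$ this union contains the parts of $\Gamma_k$ and of $\supp\nu_k'$ in $\overline B(0,\frac54)$, since both sets tend to $P$. Choose $y_i\in\Gamma_k\cap B(z_i,\eps/32)$ where $\alpha(\cdot,\eps)$ is at most its $\mu_k$-average on that ball. Let $B^i=B(y_i,\eps)$, and let $\nu^i$ be a model for $B^i$. For large $k$ the planes of $\nu^i$ and $\nu_k'$ meet $\frac12B^i$, so \eqref{eq flat} gives
\begin{align*}
[\mu_k-\nu_k']_{B^i}&\le[\mu_k-\nu^i]_{B^i}+C\langle\nu^i-\nu_k'\rangle_{B^i}\\
&\le C\alpha(y_i,\eps)\mu_k(B^i)+C\langle\mu_k-\nu_k'\rangle_{B^i}.
\end{align*}
The last term is $o(\alpha_k)$, and the number of indices is bounded in terms of $\eps$. Each $f_2\vartheta_i$ is $C$-Lipschitz and vanishes outside $B^i$. Hence
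\[
\Big|\int f_2\,d(\mu_k-\nu_k')\Big|\le C\eps\sum_i[\mu_k-\nu_k']_{B^i}\le C_2\,\eps\fint_{B(0,2)}\alpha(y,\eps)\,d\mu_k(y)+o(\alpha_k).
\]
Take $C_1=2C_2$. Since \eqref{eq point} fails, the first term on the right is at most $\alpha_k/2$. The supremum over $f$ now gives
\[
\alpha_k\le[\mu_k-\nu_k']_{B(0,1)}\le\tfrac12\alpha_k+o(\alpha_k),
\]
which is impossible.
\end{proof}

\subsection{Proof of Theorem \ref{mt2}}
We prove a stronger form of \eqref{eq mt2}, which Corollary \ref{cor ae} needs. Let $E_0\subset\Gamma$ be a Borel set such that
\begin{equation}\label{dense}
\mu(E_0\cap B(z,r))\ge\tfrac12\mu(B(z,r))\qquad\text{for }z\in E,\ 0<r<R .
\end{equation}
We claim that
\begin{equation}\label{strong conv}
\iint_{S(E)}\alpha^2d\pi\le C\mu(B)+C\iint_{S(E)}\mathbf 1_{E_0}(x)\,\psi_u^2\,d\pi .
\end{equation}
The case $E_0=\Gamma$ is \eqref{eq mt2}.

Let $\mathcal I=\iint_S\alpha^2d\pi$, which is finite. For $(x,r)\in S$, the set $E_0\cap B(x,2r)$ has measure at least $C^{-1}\mu(B(x,r))$, and $\alpha(x,r)\le C\alpha(y,3r)$ for each of its points $y$. Fubini's theorem and \eqref{layer} give
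\begin{equation}\label{restrict}
\mathcal I\le C\mu(B)+C\iint_S\mathbf 1_{E_0}(x)\,\alpha^2\,d\pi .
\end{equation}
We apply \eqref{eq point} for $r<R/N$; the other scales contribute at most $C_\eps\mu(B)$. By \eqref{eq tilde}, Lemma \ref{lem tail} and \eqref{star}, the integrals of $\wt\beta_u^{\,2}$ and $(\alpha^*)^2$ over $S$ are at most $C\mu(B)+C\mathcal I$. If $(x,r)\in S$ and $y\in B(x,2r)$, then $(y,\eps r)\in S_{3/\eps}$. By \eqref{layer},
\[
\iint_S\fint_{B(x,2r)}\alpha(y,\eps r)^2d\mu(y)\,d\pi\le C\iint_{S_{3/\eps}}\alpha^2d\pi\le C\mathcal I+C_\eps\mu(B),
\]
where $C$ does not depend on $\eps$. Altogether,
\[
\mathcal I\le C_\eps\mu(B)+C_\eps\iint_S\mathbf 1_{E_0}(x)\,\psi_u^2\,d\pi+C\eps^2\mathcal I .
\]
We fix $\eps$ with $C\eps^2\le\frac12$, absorb the last term, and let $h_0\to0$. \qed

\section{Absolute continuity and rectifiability}\label{sec cor}

\begin{proof}[Proof of Corollary \ref{cor Carl}]
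Take $E=\Gamma\cap B$. Then $S(E)$ contains $E\times(0,R)$ and is contained in $2B\times(0,R)$. Part (2) follows from Theorem \ref{mt2} and the inequality $\psi_G\le\beta_G$.

Under the assumptions of part (1), the two theorems give $\int_B|\log k|\,d\mu\le C'\mu(B)$ for all $B$. Let $F\subset B$ satisfy $\omega(F)\le\tau^2\omega(B)$, with $0<\tau<1$. Then
\[
\mu(F)\le\mu(B\cap\{k<\tau\})+\tau^{-1}\int_Fk\,d\mu\le\Big(\frac{C'}{\log(1/\tau)}+\tau\Big)\mu(B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor ae}]
Let $\mathcal R$ be the set of points of $\Gamma$ where $\int_0^1\alpha(x,r)^2\frac{dr}r<\infty$. We first check that $\mathcal R$ is the rectifiable part of $\mu$. Write $\alpha_d$ for the version of $\alpha$ that uses only planes of dimension $d$. For $d\ge1$ we use two known results.
\begin{itemize}
\item If $\int_0^1\alpha_d(x,r)^2\frac{dr}r<\infty$ on a Borel set, then the restriction of the doubling measure $\mu$ to this set is $d$-rectifiable. This is the main theorem of \cite{ATT}.
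\item For any finite measure and any $d$-dimensional Lipschitz graph, the same integral, with $\alpha_d$ normalized by $r^d$ instead of $\mu(B)$, is finite $\HH^d$-almost everywhere on the graph \cite[Lemma 2.1]{To2}.
\end{itemize}
A $d$-rectifiable measure has positive $d$-density almost everywhere, and the atoms of a doubling measure are isolated. So $\mathcal R$ contains almost all of the rectifiable part. Conversely, let $x\in\mathcal R$. Then $\alpha(x,r)\to0$, because $\alpha(x,r)\le C\alpha(x,r')$ for $r\le r'\le2r$. By Lemma \ref{lem flat}, the models for $B(x,r)$ have one and the same dimension $d$ for all small $r$. If $d=0$, Lemma \ref{lem close} shows that $x$ is isolated. If $d\ge1$, the theorem of \cite{ATT} applies.

By the density theorem, almost all of any Borel set $E_0$ is covered by countably many sets $E\subset E_0$, each contained in an arbitrarily small ball $B$ centered on $\Gamma$ for which \eqref{dense} holds. We take these balls so small that the pole lies outside $2MB$.

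First let $E_0$ be a set on which $\int_0^1\alpha^2\frac{dr}r$ is bounded. By \eqref{restrict}, $\iint_{S(E)}\alpha^2d\pi<\infty$. Since $E\times(0,R)\subset S(E)$, the first assertion of Theorem \ref{mt2} shows that (2) holds, and that $\log k$ is finite, almost everywhere on $E$. Countably many such sets $E_0$ cover $\mathcal R$. This proves that (1) implies (2), and the assertion about $d\omega/d\mu$.

Clearly (2) implies (3). Finally, let $E_0$ be a set on which $\int_0^{r_0}\psi_G^2\frac{dr}r$ is bounded, for a fixed small $r_0$, and take $R<r_0$. By \eqref{strong conv}, $\iint_{S(E)}\alpha^2d\pi<\infty$. So almost every point of $E$ lies in $\mathcal R$, and (3) implies (1).
\end{proof}

\end{document}
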